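\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Finite jet determination without minimality]{Finite jet determination
of automorphisms of real-analytic germs without minimality}
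\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\C^N$ be an irreducible holomorphically nondegenerate germ of a
real-analytic set. We prove that its automorphisms are determined by a finite
jet unless a nonconstant formal meromorphic function is real-valued on $X$. The
germ may be singular, nowhere minimal, or totally real at its generic points, so
the conclusion can hold at the base point and fail at almost all nearby points.
In general, automorphisms are determined by a finite jet along a submanifold
whose dimension is the number of independent real-valued functions. When this
number is at most one, we obtain a necessary and sufficient condition for finite
jet determination. Finally, we use Nagata's counterexample to Hilbert's
fourteenth problem to show that ``meromorphic'' cannot in general be replaced by
``holomorphic''.
\end{abstract}

\maketitle

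\section{Introduction}

By H.~Cartan's uniqueness theorem, an automorphism of a bounded domain is
determined by its $1$-jet at one point. The subject of this paper is the local CR
counterpart of this statement.

\begin{prob}\label{problem}
Let $X$ be a germ at $0$ of a real-analytic subset of $\C^N$. When is there an
integer $k$ such that the germs of biholomorphisms preserving $(X,0)$ are
determined by their $k$-jets at $0$?
\end{prob}

Two obstructions are known from the work of Baouendi, Ebenfelt and Rothschild
\cite{BER1}. The first is holomorphic degeneracy in the sense of Stanton
\cite{St}, that is, the presence of a holomorphic vector field tangent to $X$.
The second is a nonconstant holomorphic function $u$ which is real-valued on $X$,
together with a nonzero infinitesimal automorphism $Y$. Indeed, we may assume
$u(0)=0$, and the flows of the fields $u^kY$ are then tangent to the identity to
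arbitrarily high order.

For hypersurfaces in $\C^N$, $N\ge2$, only the first obstruction matters. After
the Levi-nondegenerate case \cite{CM}, finite jet determination was established
at finitely nondegenerate points in \cite{BER1}, at minimal points by Baouendi,
Mir and Rothschild \cite{BMR}, and in $\C^2$ by Ebenfelt, Lamel and Zaitsev
\cite{ELZ}. Lamel and Mir \cite{LM} treated all points of generically
Levi-nondegenerate hypersurfaces by means of a blow-up, and Juhlin \cite{Ju}
settled the case of all holomorphically nondegenerate hypersurfaces. The results
of \cite{BER1,BMR} also apply at minimal points in higher codimension.

In all of these results, finite jet determination holds at the generic points of
$X$, and the task is to carry it over to the degenerate ones. There are two large
classes of germs for which the situation is reversed. The first consists of the
nowhere minimal CR manifolds. At a generic point of such a manifold there are
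real-valued holomorphic functions, and the space of infinitesimal automorphisms
is zero or infinite-dimensional \cite{BER1}. These functions need not extend to
the points where the CR orbits drop in dimension. Lebl \cite{Le} proved that at
the points which he calls almost minimal, the convergent infinitesimal
automorphisms of a holomorphically nondegenerate manifold form a
finite-dimensional space. The second class consists of the $N$-dimensional germs
which are totally real at their generic points, such as surfaces in $\C^2$ with a
complex tangent. Generically they are equivalent to $\R^N$. Their automorphisms
have been studied for particular types of complex tangents by means of normal
forms, for instance by Moser and Webster \cite{MW} and by Huang and Yin
\cite{HY}. In both classes, rigidity has to come from the singularity itself.

We give a criterion which applies to all of these germs at once. We call an
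irreducible germ $X$ \emph{holomorphically nondegenerate} if there are points
arbitrarily close to $0$ near which $X$ is a holomorphically nondegenerate
generic submanifold of dimension $\dim X$. For generic submanifolds this is the
usual notion, and for the second class above it is automatic. A \emph{first
integral} of $X$ is a quotient of two formal power series in $Z\in\C^N$ which is
real-valued on $X$ (see \S\ref{s:notation}). Our main theorem reads as follows.

\begin{thm}\label{t:main}
Let $X\subset\C^N$ be an irreducible holomorphically nondegenerate real-analytic
germ at $0$ whose first integrals are all constant. Then there is an integer $k$
such that the formal, and in particular the holomorphic, automorphisms of $(X,0)$
are determined by their $k$-jets at $0$.
\end{thm}

Thus, apart from holomorphic degeneracy, Cartan's theorem can only fail for
germs lying in a formal, possibly singular, Levi-flat hypersurface
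$\operatorname{Im}(f\bar g)=0$. A connected generic submanifold which is minimal
at some point has only constant first integrals. Theorem~\ref{t:main} therefore
contains the jet determination of automorphisms in \cite{BMR,ELZ,LM,Ju} and its
analogue in every codimension. In \S\ref{s:examples} we give germs in both of
the above classes to which it applies, although finite jet determination fails
on a dense open subset.

Theorem~\ref{t:main} is a special case of a statement with no hypothesis on the
first integrals. Let $r(X)$ be the largest number of first integrals
$u_1,\dots,u_r$ with $du_1\wedge\dots\wedge du_r\ne0$.

\begin{thm}\label{t:general}
For every $N$ there is an integer $C(N)$ with the following properties. Let
$X\subset\C^N$ be an irreducible holomorphically nondegenerate real-analytic germ
at $0$.
\begin{enumerate}
\item[(i)] Any $C(N)+1$ formal infinitesimal automorphisms of $X$ are linearly
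dependent over the field of first integrals.
\item[(ii)] There are a complex submanifold $\Sigma$ through $0$ of dimension
$r(X)$ and an integer $k$ such that the formal automorphisms of $(X,0)$ are
determined by their $k$-jets along $\Sigma$. If $r(X)\ge1$, one may take
$k=C(N)+1$.
\end{enumerate}
\end{thm}

It remains to compare these results with the second obstruction, which involves
holomorphic rather than meromorphic functions. When $r(X)\le1$, we get a
complete answer to the formal version of Problem~\ref{problem}.

\begin{thm}\label{t:one}
Let $X$ be as in Theorem~{\rm\ref{t:general}}, with $r(X)\le1$. The following are
equivalent.
\begin{enumerate}
\item[(a)] The formal automorphisms of $(X,0)$ are not determined by their jets
of any fixed order at $0$.
\item[(b)] Some nonconstant formal power series is real-valued on $X$, and $X$
has a nonzero formal infinitesimal automorphism.
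\end{enumerate}
\end{thm}

\begin{cor}\label{c:two}
Let $M\subset\C^N$ be a connected holomorphically nondegenerate generic
real-analytic submanifold whose generic CR orbits have codimension at most one
in $M$; this holds if $M$ has codimension two and $N\ge3$. Let $p\in M$. If no
nonconstant holomorphic germ at $p$ is real-valued on $M$, then the automorphisms
of $(M,p)$ are determined by a finite jet at $p$.
\end{cor}

In general, however, the two known obstructions are not the only ones.

\begin{thm}\label{t:nagata}
There is a holomorphically nondegenerate generic real-analytic submanifold
$M\subset\C^{34}$ through $0$ on which no nonconstant formal power series is
real-valued, and which is preserved by nontrivial polynomial automorphisms of
$\C^{34}$ tangent to the identity at $0$ to arbitrarily high order.
\end{thm}

We do not solve Problem~\ref{problem} completely. For $r(X)\ge2$ we have no
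necessary and sufficient condition, and we do not know whether it suffices in
Theorem~\ref{t:main} to exclude convergent first integrals.

The proofs use neither Segre sets nor singular differential equations. An
automorphism tangent to the identity has a formal logarithm, which makes the
problem linear. The function field of the complexification of $X$ contains two
subfields, the functions of $Z$ and the functions of $\bar Z$. We attach to the
infinitesimal automorphisms a module over a ring of differential operators, which
by the reflection identity is defined over each of the two subfields. Gabber's
theorem on the involutivity of characteristic varieties \cite{Ga} shows that this
module is finite-dimensional. It then descends to the intersection of the
subfields, which is spanned by the first integrals. Characteristic varieties have
been used before to bound symmetry algebras of bracket-generating distributions,
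see e.g.\ \cite{Kr}, and the descent is a variant of Artin's lemma in Galois
theory. For other aspects of finite jet determination we refer to the survey
\cite{LMs}.

Notation is fixed in \S\ref{s:notation}. In \S\ref{s:algebra} we prove the
algebraic finiteness theorem, and in \S\ref{s:segre} we check that it applies to
holomorphically nondegenerate germs. Theorems~\ref{t:main} and \ref{t:general}
are proved in \S\ref{s:jets}, and Theorem~\ref{t:one} and its corollary in
\S\ref{s:one}. The examples and the proof of Theorem~\ref{t:nagata} are in
\S\ref{s:examples}.

\section{Notation}\label{s:notation}

We write $\cO=\C[[Z]]$, $Z\in\C^N$, and denote its maximal ideal by $\fm$. Given
an irreducible real-analytic germ $X$ at $0$, consider the convergent series
$\rho(Z,\zeta)$ such that $\rho(Z,\bar Z)$ vanishes on $X$. They form a prime
ideal, which defines the complexification $\cX\subset\C^{2N}$, an irreducible
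germ of complex dimension $\dim X$. The ideal $I$ which they generate in
$\C[[Z,\zeta]]$ is again prime. (See \cite{Nar,Ru} for these facts.) It is stable
under the conjugation $(\sigma\rho)(Z,\zeta)=\bar\rho(\zeta,Z)$, where the bar
conjugates the coefficients.

A \emph{formal automorphism} of $X$ is an invertible formal map $H$ of $(\C^N,0)$
such that the substitution $\Phi_H\rho=\rho(H(Z),\bar H(\zeta))$ maps $I$ onto
$I$. A \emph{formal infinitesimal automorphism} is a derivation
\[
Y=a(Z)\cdot\partial_Z+\bar a(\zeta)\cdot\partial_\zeta,\qquad a\in\cO^N,
\]
with $Y(I)\subset I$. A quotient $f/g$, with $f,g\in\cO$ and $g\neq 0$, is
\emph{real-valued on $X$}, or a \emph{first integral}, if
$f(Z)\bar g(\zeta)-g(Z)\bar f(\zeta)\in I$. If $\Sigma$ is a complex submanifold
through $0$ with ideal $I_\Sigma\subset\cO$, two formal maps have the same
\emph{$k$-jet along $\Sigma$} if they agree modulo $I_\Sigma^{k+1}$.

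Given derivations $L_1,\dots,L_N$ and a word $J=(J_1,\dots,J_\ell)$ in the letters
$1,\dots,N$, we put $|J|=\ell$ and $L^J=L_{J_1}\cdots L_{J_\ell}$. Derivations act
on vectors componentwise.

\section{A finiteness theorem for pairs of differential fields}\label{s:algebra}

This section is purely algebraic. The next definition lists the properties of the
complexification that we need.

\begin{defin}\label{d:segre}
A \emph{Segre system of size $N$} consists of a field $K$ of characteristic zero,
subfields $K_1,K_2$, vectors $Z^1\in K_1^N$ and $Z^2\in K_2^N$, and a $K$-vector
space $T$ of derivations of $K$ which is closed under commutators. We set
\[
p_i(D)=DZ^i\quad(D\in T),\qquad F=K_1\cap K_2,
\]
\[
\fs=\{Y\in T:\ YZ^1\in K_1^N,\ YZ^2\in K_2^N\},
\]
and we require the following, for $(i,i')=(1,2)$ and $(2,1)$.
\begin{enumerate}
\item[(S1)] The map $(p_1,p_2)\colon T\to K^{2N}$ is injective, and
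$p_i\colon T\to K^N$ is onto.
\item[(S2)] There are derivations $\partial^i_1,\dots,\partial^i_N$ of $K_i$ such
that $Du=\sum_j(DZ^i_j)\,\partial^i_ju$ for all $u\in K_i$ and $D\in T$.
\item[(S3)] There are $L_1,\dots,L_N\in\ker p_i$ and $N\times N$ matrices $B_J$
over $K$ such that
\[
YZ^i=\sum_{|J|\le N}B_J\,L^J(YZ^{i'})\qquad\text{for all }Y\in\fs .
\]
\end{enumerate}
\end{defin}

Note that $\fs$ is a vector space over $F$. The aim of the section is to prove:

\begin{prop}\label{p:finite}
For every $N$ there is an integer $C(N)$ such that $s:=\dim_F\fs\le C(N)$ for
every Segre system of size $N$. Moreover, every $F$-linear map
$\lambda\colon\fs\to K_1$ has the form
\begin{equation}\label{e:lambda}
\lambda(Y)=\sum_{j=1}^N\sum_{|J|<s}c_{j,J}\,(\partial^1)^J(YZ^1_j),
\qquad c_{j,J}\in K_1 .
\end{equation}
\end{prop}

We recall the result of Gabber that we shall use. Let $U=\bigcup_{k\ge0}U_k$ be a
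filtered ring such that $\gr U$ is a commutative Noetherian $\Q$-algebra. The
commutator in $U$ induces a Poisson bracket on $\gr U$. Let $\cN$ be a left
$U$-module with finitely many generators $a_j$, filtered by
$\cN^k=\sum_jU_ka_j$. The \emph{characteristic ideal} of $\cN$ is the radical of
the annihilator of $\gr\cN$ in $\gr U$. It is a standard fact that it does not
depend on the choice of generators.

\begin{thm}[Gabber \cite{Ga}]\label{t:gabber}
The characteristic ideal is closed under the Poisson bracket.
\end{thm}

\begin{proof}[Proof of Proposition~{\rm\ref{p:finite}}]
\emph{Step 1: the module.} Call a subspace of $T$ \emph{$i$-rational} if it is
defined by linear equations on $p_i(D)$ with coefficients in $K_i$. By (S1), this
means that it contains $\ker p_i$ and is spanned by elements $D$ with
$p_i(D)\in K_i^N$. Call it \emph{admissible} if it is $1$-rational, $2$-rational
and closed under commutators. The space $T$ is admissible, and so is any
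intersection of admissible subspaces. Let $\cG$ be the smallest admissible
subspace. By (S2), the space of all $D\in T$ which annihilate $F$ is admissible.
Hence $\cG$ annihilates $F$.

Let $U$ be the ring of operators on $K$ generated by $K$ and $\cG$, and let $U_k$
be the $K$-span of the products of at most $k$ elements of $\cG$. Since $\cG$ is
closed under commutators, $\gr U$ is a commutative $K$-algebra. It is generated
by the symbols of a basis of $\cG$, and so it is Noetherian.

The operators in $U$ are $F$-linear, so $U$ acts on $\Hom_F(\fs,K)$ by
composition. Define $a^i_j\in\Hom_F(\fs,K)$ by $a^i_j(Y)=YZ^i_j$. Since $\cG$
contains $\ker p_1$ and $\ker p_2$, condition (S3) gives
\begin{equation}\label{e:module}
\cN:=\sum_jU a^1_j=\sum_jU a^2_j .
\end{equation}

\emph{Step 2: $\cN$ has finite dimension over $K$.} Let $\cG'$ be the $K$-space of
those $D\in\cG$ whose symbol in $U_1/U_0$ lies in the characteristic ideal of
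$\cN$. By Theorem~\ref{t:gabber}, $\cG'$ is closed under commutators. We claim
that it is $i$-rational for $i=1,2$.

Fix $i$, and filter $\cN$ by means of the generators $a^i_j$. Choose a basis
$D_1,\dots,D_m$ of $\cG$ with $p_i(D_\mu)\in K_i^N$. By (S2), each $D_\mu$ maps
$K_i$ into itself. Let $\cN_i^k$ be the $K_i$-span of the elements
$D_{\mu_1}\cdots D_{\mu_\ell}a^i_j$ with $\ell\le k$. These maps take their values
in $K_i$, and the natural map
\[
K\otimes_{K_i}\Hom_F(\fs,K_i)\longrightarrow\Hom_F(\fs,K)
\]
is injective, as one sees by using a basis of $K$ over $K_i$. Therefore
\begin{equation}\label{e:basechange}
\cN^k=K\otimes_{K_i}\cN_i^k,\qquad
\gr\cN=K\otimes_{K_i}G_i,\quad G_i:=\bigoplus_k\cN_i^k/\cN_i^{k-1}.
\end{equation}
Let the indeterminate $\xi_\mu$ act on $\gr\cN$ as the symbol of $D_\mu$. This
action preserves $G_i$ and makes it a finitely generated module over
$K_i[\xi_1,\dots,\xi_m]$. Let $R_i$ be the radical of its annihilator.
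Annihilators commute with extension of the ground field, and in characteristic
zero a reduced algebra stays reduced under such an extension. So the radical of
the annihilator of $\gr\cN$ in $K[\xi]$ is $K\otimes_{K_i}R_i$. It follows that
$\cG'$ is spanned by elements $\sum c_\mu D_\mu$ with $c_\mu\in K_i$.
Furthermore, an element of $\ker p_i$ annihilates $K_i$, hence all the $\cN_i^k$,
so its symbol annihilates $\gr\cN$. Thus $\ker p_i\subset\cG'$, and the claim is
proved.

Consequently $\cG'$ is admissible, and $\cG'=\cG$. Every $\xi_\mu$ therefore acts
nilpotently on the finitely generated $K[\xi]$-module $\gr\cN$, and
$\dim_K\cN<\infty$.

\emph{Step 3: descent to $F$.} Let $Y_1,\dots,Y_t\in\fs$ be linearly independent
over $F$, and consider the subspace
\[
W=\{(\lambda(Y_1),\dots,\lambda(Y_t)):\lambda\in\cN\}\subset K^t .
\]
By \eqref{e:basechange}, $W$ is spanned by vectors of $K_1^t$, and also by
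vectors of $K_2^t$. Its basis in reduced row echelon form is unique, so the
entries of this basis lie in $K_1\cap K_2=F$. If $W\ne K^t$, some nonzero
$c\in F^t$ is therefore orthogonal to $W$. Then all the $a^i_j$ vanish on
$\sum c_\mu Y_\mu$, and this combination is zero by (S1), a contradiction. Hence
$W=K^t$ and $t\le\dim_K\cN$.

This proves that $s$ is finite and that $\cN=\Hom_F(\fs,K)$ has dimension $s$. We
may assume $s\ge1$. The spaces $\cN^k$ increase strictly until they reach $\cN$,
so $\cN^{s-1}=\cN$. By \eqref{e:basechange} with $i=1$, the space $\cN_1^{s-1}$
has dimension $s$ over $K_1$, and so it is all of $\Hom_F(\fs,K_1)$. Together
with (S2), this gives \eqref{e:lambda}.

\emph{Step 4: the uniform bound.} Suppose that there is a sequence of Segre
systems of size $N$ for which $s$ tends to infinity. Take the ultraproduct of all
the data, including the $\partial^i_j$, $L_j$ and $B_J$, with respect to a
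nonprincipal ultrafilter. The sums in (S2) and (S3) have a number of terms
depending only on $N$, so the result is a Segre system of size $N$. Its field $F$
and its space $\fs$ are the ultraproducts of those of the given systems. Hence
$\dim_F\fs=\infty$ for this system, contrary to Step 3.
\end{proof}

\section{The Segre system of a holomorphically nondegenerate germ}\label{s:segre}

From here to the end of \S\ref{s:one}, $X$ is an irreducible holomorphically
nondegenerate germ. Let $K$ be the quotient field of $\C[[Z,\zeta]]/I$. Let $T$
be the space of all
\[
D=\alpha\cdot\partial_Z+\beta\cdot\partial_\zeta,\qquad\alpha,\beta\in K^N,
\]
such that $D\rho=0$ in $K$ for every $\rho\in I$. These induce derivations of
$K$, and the usual formula for the bracket shows that $T$ is closed under
commutators.

\begin{prop}\label{p:segre}
The rings $\C[[Z]]$ and $\C[[\zeta]]$ inject into $K$. Their quotient fields
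$K_1,K_2$, together with $K$, $T$ and $Z^1=Z$, $Z^2=\zeta$, form a Segre system
of size $N$.
\end{prop}

\begin{proof}
Let $\rho=(\rho_1,\dots,\rho_m)$ be convergent generators of the ideal of $\cX$,
and let $d=2N-\dim X$. On a small representative, $\cX$ has pure codimension $d$
and $\rho$ generates its ideal at every point. In particular the Jacobian matrix
$(\rho_Z,\rho_\zeta)$ has rank at most $d$ on $\cX$.

By hypothesis there are points $q$ arbitrarily close to $0$ near which $X$ is a
holomorphically nondegenerate generic submanifold of codimension $d$. Near such a
point, $X$ is maximally totally real in a branch of $\cX$. By moving $q$ slightly
we can therefore keep $(q,\bar q)$ outside any given nowhere dense analytic
subset of $\cX$, and in particular outside the singular locus. Since $X$ is
generic at $q$, both $\rho_Z$ and $\rho_\zeta$ then have rank $d$ at
$(q,\bar q)$. As $q$ is arbitrarily close to $0$, the three matrices $\rho_Z$,
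$\rho_\zeta$ and $(\rho_Z,\rho_\zeta)$ all have rank $d$ over $K$. Hence the
equation $\rho_Z\alpha+\rho_\zeta\beta=0$ which defines $T$ can be solved for
$\beta$ given $\alpha$, and conversely. This is (S1).

If $f\in\C[[Z]]\cap I$, then $Df=0$ for all $D\in T$, and by (S1) all first
derivatives of $f$ lie in $I$. By iteration all derivatives of $f$ lie in the
proper ideal $I$, so $f=0$. The same holds for $\C[[\zeta]]$. Condition (S2) is
now the chain rule.

The space $\ker p_1$ has dimension $n=N-d$. It has a basis $L_1,\dots,L_n$ with
convergent coefficients, and we put $L_j=0$ for $j>n$. The fields
$L_1,\dots,L_n$ are independent outside a nowhere dense analytic subset of $\cX$,
so we may assume that they form a basis of the CR vector fields of $X$ near $q$.
A holomorphically nondegenerate generic submanifold is $\ell$-nondegenerate, with
$\ell\le n$, on a dense open set \cite[Chapter XI]{BERbook}. We may thus also
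assume that the vectors $L^J\rho_{\mu,Z}$, $|J|\le N$, $1\le\mu\le m$, span $\C^N$
at $(q,\bar q)$. As before, it follows that they span $K^N$.

Let $Y\in\fs$. Then $\rho_{\mu,Z}\cdot YZ=-\rho_{\mu,\zeta}\cdot Y\zeta$. The
$L_j$ annihilate $YZ\in K_1^N$, so we obtain the reflection identities
\[
(L^J\rho_{\mu,Z})\cdot YZ=-L^J(\rho_{\mu,\zeta}\cdot Y\zeta).
\]
Selecting $N$ independent vectors on the left and solving for $YZ$ gives (S3) for
$i=1$. The case $i=2$ follows by conjugation.
\end{proof}

The conjugation $\sigma$ acts on $K$ and exchanges $K_1$ and $K_2$. The first
integrals are the elements of $K_1$ fixed by $\sigma$. They form a field $F_\R$,
and $F=F_\R\oplus iF_\R$. Hence $r(X)$ is the dimension of the $K_1$-span of
$\{du:u\in F\}$. Every nonzero formal infinitesimal automorphism defines a
nonzero element of $\fs$ which commutes with $\sigma$.

\begin{rem}\label{r:orbits}
Let $X$ be a generic submanifold whose generic CR orbits have codimension $c$ in
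$X$. The elements of $\ker p_1$ and $\ker p_2$ and their iterated commutators
span a subspace of codimension $c$ in $T$, which annihilates $F$. Since $p_1$ is
onto, it follows that $r(X)\le c$. In particular $r(X)=0$ if $X$ is minimal at
some point of a connected representative.
\end{rem}

\section{Jets along a submanifold and proof of Theorems~\ref{t:main}
and~\ref{t:general}}\label{s:jets}

\subsection{Reduction to vector fields}
The following classical fact is the reason for working with formal series.

\begin{lem}\label{l:log}
Let $\mathfrak a\subset\fm^2$ be an ideal of $\cO$. There is a formal automorphism
$H\ne{\rm Id}$ of $X$ with $H\equiv{\rm Id}$ modulo $\mathfrak a$ if and only if
there is a formal infinitesimal automorphism $Y\ne0$ with $YZ\equiv0$ modulo
$\mathfrak a$.
\end{lem}

\begin{proof}
Given $H$, the operator $\Delta=\Phi_H-1$ raises the order of every series. Hence
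$Y=\sum_{j\ge1}(-1)^{j-1}\Delta^j/j$ converges in the Krull topology. On each
algebra of jets it is the logarithm of a unipotent automorphism, so $Y$ is a
derivation and $\exp Y=\Phi_H$. It commutes with $\sigma$ and preserves the
closed subspaces $I$ and $\cO$. By Taylor's formula $\Delta\cO\subset\mathfrak a$,
so $YZ\equiv0$ modulo $\mathfrak a$. Conversely, given $Y$, the map $H=(\exp Y)Z$
has the required properties.
\end{proof}

Fix a basis $Y_1,\dots,Y_s$ of $\fs$ over $F$, and write
$Y=\sum_\mu\lambda_\mu(Y)Y_\mu$ with $\lambda_\mu(Y)\in F$. We apply
Proposition~\ref{p:finite} to the $\lambda_\mu$ and clear denominators. This gives
a series $g\in\cO\setminus\{0\}$ such that
\begin{equation}\label{e:coeff}
g\,\lambda_\mu(Y)=\sum_{j=1}^NQ_{\mu j}(YZ_j),\qquad Y\in\fs,\quad1\le\mu\le s,
\end{equation}
where the $Q_{\mu j}$ are linear differential operators in $Z$ of order less than
$s$, with coefficients in $\cO$. Neither $g$ nor the $Q_{\mu j}$ depend on $Y$.

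\subsection{Choice of the submanifold}
For a complex submanifold $\Sigma$ through $0$ of dimension less than $N$, let
$\nu_\Sigma$ be the order of vanishing along $\Sigma$. It extends to a valuation
of $K_1$.

\begin{lem}\label{l:sigma}
Suppose that $r=r(X)<N$. There is a complex submanifold $\Sigma$ through $0$ of
dimension $r$ such that $\nu_\Sigma(u)=0$ for all $u\in F\setminus\{0\}$. If
$r\ge1$, it can be chosen with $\nu_\Sigma(g)=0$.
\end{lem}

\begin{proof}
If $r=0$, then $F=\C$ and we take $\Sigma=\{0\}$. Otherwise choose
$u_l=f_l/g_l\in F$, $1\le l\le r$, with independent differentials, and put
\[
\omega=g\,(g_1\cdots g_r)^3\,du_1\wedge\dots\wedge du_r .
\]
This is the product of $g\,g_1\cdots g_r$ with a nonzero $r$-form whose
coefficients are in $\cO$. Let $\omega_0$ be its nonzero homogeneous part of
lowest degree.

Consider polynomial maps $\gamma\colon\C^r\to\C^N$ of degree at most two with
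$\gamma(0)=0$. The value and the derivative of such a map at $(1,0,\dots,0)$ can
be prescribed arbitrarily. So a generic $\gamma$ is an immersion at $0$ and
satisfies $\gamma^*\omega_0\ne0$. The Taylor coefficients of $(t\gamma)^*\omega$
are polynomials in $t\in\C$. They are not all zero, because the homogeneous parts
of $\omega$ contribute different powers of $t$. Choose $t\ne0$ with
$(t\gamma)^*\omega\ne0$, and let $\Sigma$ be the image of the germ $t\gamma$.

Take coordinates $(x,y)\in\C^r\times\C^{N-r}$ with $\Sigma=\{y=0\}$. By
construction, $\nu_\Sigma$ vanishes on $g$, on the $g_l$ and on
$\det(\partial u_l/\partial x_j)$. By Cramer's rule there is a vector field
\[
V=y\cdot\partial_y+c\cdot\partial_x,\qquad c\in K_1^r,\quad\nu_\Sigma(c_j)\ge1,
\]
which annihilates $u_1,\dots,u_r$. By the definition of $r$, it annihilates $F$.
For $f\in\cO\setminus\{0\}$, Euler's identity shows that $Vf/f$ differs from the
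integer $\nu_\Sigma(f)$ by an element of positive valuation. The same then holds
for quotients of such series. If $u\in F\setminus\{0\}$, then $Vu=0$, and so
$\nu_\Sigma(u)=0$.
\end{proof}

\subsection{Proof of Theorems~\ref{t:main} and~\ref{t:general}}
By Propositions~\ref{p:finite} and \ref{p:segre}, any $C(N)+1$ formal
infinitesimal automorphisms satisfy a nontrivial linear relation over $F$. They
commute with $\sigma$, so the real and imaginary parts of the coefficients give
relations over $F_\R$. This proves Theorem~\ref{t:general}(i).

Part (ii) is trivial if $r(X)=N$. Otherwise take $\Sigma$ from
Lemma~\ref{l:sigma}, and put $k=C(N)+1+\nu_\Sigma(g)$. Suppose that two distinct
formal automorphisms $H_1,H_2$ have the same $k$-jet along $\Sigma$. Then
$H_2^{-1}\circ H_1\equiv{\rm Id}$ modulo $I_\Sigma^{k+1}$. By Lemma~\ref{l:log},
there is $Y\in\fs\setminus\{0\}$ such that the components of $YZ$ lie in
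$I_\Sigma^{k+1}$. A differentiation lowers $\nu_\Sigma$ by at most one, so
\eqref{e:coeff} gives
\[
\nu_\Sigma(\lambda_\mu(Y))\ge k+1-s-\nu_\Sigma(g)>0\qquad\text{for all }\mu .
\]
By Lemma~\ref{l:sigma} all the $\lambda_\mu(Y)$ vanish. Thus $Y=0$, a
contradiction. This proves (ii), and Theorem~\ref{t:main} is the case $r(X)=0$.
\qed

\begin{rem}
Proposition~\ref{p:segre} holds, with the same proof, if convergent series are
used throughout. Hence so does Theorem~\ref{t:general}(i). In particular, if no
nonconstant convergent meromorphic germ is real-valued on $X$, then the
convergent infinitesimal automorphisms form a space of dimension at most $C(N)$.
For generic submanifolds this hypothesis is the modulus uniqueness property of
\cite{Le}. It follows from almost minimality, under which finite dimensionality
was proved there.
\end{rem}

\section{Germs with one first integral and proof of
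Theorem~\ref{t:one}}\label{s:one}

\begin{proof}[Proof of Theorem~{\rm\ref{t:one}}]
Assume (b). Let $u\in\fm\setminus\{0\}$ be real-valued on $X$, and let $Y\ne0$ be
a formal infinitesimal automorphism with $YZ=a$. Since
$u(Z)-\bar u(\zeta)\in I$, each $u^ka$ also defines a formal infinitesimal
automorphism. Lemma~\ref{l:log} gives (a).

Assume (a). By Lemma~\ref{l:log} there are nonzero formal infinitesimal
automorphisms vanishing to arbitrarily high order. By \eqref{e:coeff} there are
then series $f_j\in\cO\setminus\{0\}$, $j\ge1$, such that
\[
v_j:=f_j/g\in F,\qquad\ord f_j\to\infty .
\]
In particular $F\ne\C$, so there is a nonconstant first integral $u=f_0/g_0$,
with $f_0,g_0\in\cO$ coprime. If $f_0$ or $g_0$ is a unit, then $1/u$ or $u$ is a
power series, and (b) holds. We suppose that $f_0,g_0\in\fm$ and derive a
contradiction.

Since $r(X)\le1$, there are $b_j,h_j\in\cO$ with $h_j\ne0$ and
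\begin{equation}\label{e:dependent}
h_j\,dv_j=b_j\,du .
\end{equation}
The series $f_0-cg_0$, $c\in\C$, are uncountably many pairwise coprime nonunits.
So one of them has a prime factor $\pi$ which divides none of the countably many
series $g_0$, $g$, $f_j$, $h_j$ ($j\ge1$). Let $E$ be the quotient field of
$\cO/(\pi)$. After a linear change of coordinates we may take $\pi$ to be a
Weierstrass polynomial in $Z_N$. Then $E$ is a finite extension of the quotient
field $E_0$ of $\C[[Z_1,\dots,Z_{N-1}]]$, and the derivations
\[
D_l=\partial_{Z_l}-\frac{\pi_{Z_l}}{\pi_{Z_N}}\,\partial_{Z_N},\qquad l<N,
\]
of $E$ extend the partial derivatives of $E_0$.

The image of $u$ in $E$ is constant. By \eqref{e:dependent}, all the $D_l$
annihilate the image of $v_j$. Differentiating the minimal polynomial of this
image over $E_0$ shows that its coefficients are constant. The image of $v_j$ is
therefore a complex number $c_j$, and $c_j\ne0$ because $\pi$ does not divide
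$f_j$. So $g\equiv f_j/c_j$ modulo $\pi$ for all $j$. Since $\ord f_j\to\infty$,
Krull's intersection theorem shows that $\pi$ divides $g$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{c:two}}]
If $M$ has codimension two and $N\ge3$, then $M$ has positive CR dimension. It is
not foliated by complex manifolds of that dimension, since it is holomorphically
nondegenerate. So its generic orbits have codimension at most one.

In general, we take $p=0$ and suppose that finite jet determination fails. By
Remark~\ref{r:orbits} and Theorem~\ref{t:one}, some nonconstant $u\in\cO$ is
real-valued on $M$, and the generic orbits have codimension exactly one. On the
smooth germ $\cX$, the spaces $\ker p_1$ and $\ker p_2$ thus generate the kernel
of a nonzero integrable holomorphic $1$-form $\theta$, and $\theta\wedge du=0$.

By a theorem of Mattei and Moussu \cite{MM}, a germ of an integrable holomorphic
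$1$-form with a nonconstant formal power series first integral has a nonconstant
holomorphic one. Let $v$ be such a function for $\theta$. It is constant on the
fibres of the two submersions $\cX\to\C^N$, so $v=v_1(Z)=v_2(\zeta)$ with
$v_1,v_2$ holomorphic. The functions $v_1+\bar v_2$ and $i(v_1-\bar v_2)$ are
real-valued on $M$ and not both constant. This contradicts the hypothesis.
\end{proof}

\section{Examples and proof of Theorem~\ref{t:nagata}}\label{s:examples}

\subsection{Rigidity at a singular point}
We give one application of Theorem~\ref{t:main} in each of the two classes
described in the introduction.

\begin{exa}\label{x:lebl}
Let $\lambda$ be real and irrational, and consider Lebl's manifold \cite{Le}
\[
\bar w_1=e^{i|z|^2}w_1,\qquad\bar w_2=e^{i\lambda|z|^2}w_2
\]
in $\C^3$. It is nowhere minimal, and it is holomorphically nondegenerate by
Lemma~\ref{l:linear} below. In the coordinates $(z,w,\chi)$ on its
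complexification, where $\chi$ stands for $\bar z$, the space $\ker p_2$ is
spanned by $\partial_z-i\chi V$, with
$V=w_1\partial_{w_1}+\lambda w_2\partial_{w_2}$. So every $u\in F$ is independent
of $z$ and satisfies $Vu=0$. Suppose that $u$ is not constant. After subtracting
a constant, we may assume that its lexicographically lowest monomial is
$w_1^aw_2^b$ with $(a,b)\in\Z^2\setminus\{0\}$. Then $a+\lambda b=0$, which is
impossible. Hence finite jet determination holds at $0$.

It fails at every point with $w_1w_2\ne0$. There, a constant multiple of
$w_2w_1^{-\lambda}$ is real-valued, and the rotation of $z$ gives an infinitesimal
automorphism.
\end{exa}

\begin{exa}
Let $X\subset\C^2$ be any real-analytic surface of the form
\[
w=(\bar z+2z)^3+O(|z|^4).
\]
Here $K$ is the quotient field of $\C[[z,\chi]]$. If $F\ne\C$, some element of $F$
has a nonconstant initial form $R$. This is a homogeneous rational function of
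$(z,\chi)$. It is a function of $z$ and $(\chi+2z)^3$, and also of $\chi$ and
$(z+2\chi)^3$. Put $\epsilon=e^{2\pi i/3}$. Then $R$ is invariant under the linear
map $\tau_1$ which fixes $z$ and multiplies $\chi+2z$ by $\epsilon$, and under the
map $\tau_2$ which fixes $\chi$ and multiplies $z+2\chi$ by $\epsilon$.

The product $\tau_1\tau_2$ has trace $-10\epsilon$ and determinant $\epsilon^2$,
so its eigenvalues have different moduli. The finitely many lines of zeros and
poles of $R$ must then be eigenlines of $\tau_1\tau_2$, and there are one or two
of them. Being of order three, $\tau_1$ and $\tau_2$ preserve each of these
lines. But they have no common eigenline. So $F=\C$, and finite jet determination
holds at $0$. It fails at all totally real points.
\end{exa}

\subsection{Manifolds attached to linear vector fields}
We now generalize Example~\ref{x:lebl}. Let $A_1,\dots,A_\ell$ be real $n\times n$
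matrices with $A_1\ne0$, which we identify with the vector fields
$A_jw\cdot\partial_w$. Put $S(\eta)=\sum_j\eta^jA_j$ and
\begin{equation}\label{e:MA}
M_A=\bigl\{(z,w)\in\C\times\C^n:\ w=e^{iS(|z|^2)}\bar w\bigr\}
=\bigl\{(z,e^{iS(|z|^2)/2}v):\ z\in\C,\ v\in\R^n\bigr\}.
\end{equation}
This is a generic real-analytic submanifold of CR dimension one.

\begin{lem}\label{l:linear}
The manifold $M_A$ is holomorphically nondegenerate. A formal power series which
is real-valued on $M_A$ depends only on $w$ and is annihilated by all the $A_j$.
If $\Psi$ is a real polynomial automorphism of $\C^n$ which preserves the vector
fields $A_j$, then $(z,w)\mapsto(z,\Psi(w))$ preserves $M_A$.
\end{lem}

\begin{proof}
The complexification is given by $\tau=e^{-iS(z\chi)}w$. A holomorphic vector
field tangent to $M_A$ near $0$ annihilates the Taylor coefficients in $\chi$ of
the right-hand side. The first two are $w$ and $-izA_1w$, so the field is zero.

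If $u$ is real-valued on $M_A$, then $u(z,e^{iS(z\chi)}\tau)=\bar u(\chi,\tau)$.
Setting $\chi=0$ shows that $u$ depends only on $w$ and has real coefficients.
Each homogeneous part of $u$ is then invariant under $e^{iS(\eta)}$ for all
$\eta\in\C$. For small $\eta$, the matrix $S(\eta)$ therefore lies in the complex
Lie algebra of the stabilizer of this polynomial, and hence so does every $A_j$.

Finally, $\Psi$ commutes with $e^{iS(\eta)/2}$ and preserves $\R^n$. The last
assertion follows from the second description in \eqref{e:MA}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:nagata}}
By Lemma~\ref{l:linear}, we need linear vector fields with no nonconstant
invariant polynomial but with polynomial symmetries of arbitrarily high order. We
adapt the group action of Nagata \cite{Na}. Choose $P_1,\dots,P_{16}\in\R^3$ whose
coordinates are algebraically independent over $\Q$. We use the following theorem
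from \cite{Na}: \emph{if a nonzero form of degree $d$ on $\C^3$ vanishes to order
at least $m\ge1$ at every $P_i$, then $d>4m$.}

Let $w=(x,t,y)\in\C^{16}\times\C^{16}\times\C$. In $\Z^{16}\times\Z$ put
\[
\alpha=(3,\dots,3;4),\qquad\beta=(1,\dots,1;1).
\]
We grade the polynomials in $w$ by
\[
\deg t_i=(e_i;0),\qquad\deg x_i=(e_i;1),\qquad\deg y=\beta,
\]
where $e_1,\dots,e_{16}$ is the standard basis of $\Z^{16}$. For the $A_j$ we take
the following real linear vector fields:
\begin{enumerate}
\item[(A)] $\sum_ib_it_i\partial_{x_i}$, where $b$ runs through a basis of
$\{b\in\R^{16}:\sum b_iP_i=0\}$;
\item[(B)] the diagonal fields which multiply each monomial of degree $\delta$ by
$\phi(\delta)$, where $\phi$ runs through a basis of the linear forms on
$\R^{17}$ vanishing at $\alpha$.
\end{enumerate}
Let $M=M_A\subset\C^{34}$.

We claim that the polynomials $p(x,t)$ of degree $(e,\dots,e;d)$ annihilated by
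the fields (A) are exactly those of the form
\begin{equation}\label{e:invariants}
p=(t_1\cdots t_{16})^e\,q\Bigl(\sum_i\frac{x_i}{t_i}P_i\Bigr),
\end{equation}
where $q$ is a form of degree $d$ vanishing to order at least $d-e$ at every
$P_i$. Indeed, the polynomials of this degree are the products of
$(t_1\cdots t_{16})^e$ with the forms of degree $d$ in the variables
$s_i=x_i/t_i$ which have degree at most $e$ in each $s_i$. Such a form is
annihilated by the fields (A) if and only if it can be written
$q(\sum s_iP_i)$. The degree of $q(\sum s_iP_i)$ in $s_i$ is $d$ minus the order
of $q$ at $P_i$, because the remaining $P_j$ span $\C^3$. This proves the claim.

Let $u$ be a formal power series which is real-valued on $M$. By
Lemma~\ref{l:linear} it is a series in $w$ annihilated by the fields (A) and (B).
Write it as a sum of terms $y^np(x,t)$, with $p$ homogeneous for our grading and
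with distinct pairs $(n,\deg p)$. Each term is annihilated separately. If
$p\ne0$, the fields (B) force $\deg p+n\beta=m\alpha$ for an integer $m\ge0$. Then
$p$ has the form \eqref{e:invariants} with $e=3m-n$ and $d=4m-n$. The form $q$ has
degree at most $4m$ and vanishes to order at least $m$ at every $P_i$. Nagata's
theorem gives $m=0$, so the term is constant. Thus $u$ is constant.

On the other hand, for every $m\ge1$ we have
\[
\binom{4m+3}{2}-16\binom{m+1}{2}=2m+3>0 .
\]
So there is a nonzero real form $q_m$ of degree $4m+1$ which vanishes to order at
least $m$ at every $P_i$. Let $p_m$ be given by \eqref{e:invariants} with $q=q_m$
and $e=3m+1$. It is annihilated by the fields (A). Its degree is $m\alpha+\beta$,
so each field (B) multiplies $p_m$ and $y$ by the same number. Hence the real
polynomial automorphism
\[
\Psi_m(x,t,y)=(x,t,y+p_m(x,t))
\]
preserves all the $A_j$, and $(z,w)\mapsto(z,\Psi_m(w))$ preserves $M$ by
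Lemma~\ref{l:linear}. This map differs from the identity by a nonzero homogeneous
polynomial of ordinary degree $16(3m+1)$. This proves Theorem~\ref{t:nagata}.
\qed

\end{document}
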